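\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}}
\newenvironment{proof}{\par\noindent\textbf{Proof}\par\noindent}{\hfill$\Box$\par\medskip}

\title{\bf Exponential constraints for order parameters in analogical neural networks: ultrametricity and chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the two overlaps, neural and hidden, of the Hopfield network with extensively many Gaussian patterns. Barra and Guerra showed that their product obeys identities of Ghirlanda--Guerra type, in the mean and for almost every noise level.

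We prove constraints that hold for the sampled replicas themselves, at every positive load and noise level, with no perturbation, and outside an event of exponentially small probability. Up to signs, both overlaps are ultrametric, and they are organized by the same tree. Both vanish between replicas at different noise levels, and between networks whose memories differ in a positive fraction of the patterns. Violating ultrametricity or chaos therefore costs an extensive free energy.

The same holds for bounded symmetric hidden units, and so for the bipartite Sherrington--Kirkpatrick model. We also extend the Barra--Guerra identities to every noise level.
\end{abstract}

\section{Introduction}

The theory of Hebbian networks at high storage, founded on the replica trick by Amit, Gutfreund and Sompolinsky \cite{ags}, has recently acquired a rigorous free energy \cite{ali,bd,ccm}. Less is known about how the equilibrium states are arranged.

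For the analogical network, whose patterns are Gaussian, Barra and Guerra \cite{bg} approached this question through the equivalent bipartite spin glass, which has a neural overlap $q$ and a hidden overlap $p$. For almost every noise level $\beta$ they obtained the self-averaging of $p_{11}$, and the first identities of \cite{ac,gg} for the product $q_{12}p_{12}$.

The complete family of such identities implies ultrametricity \cite{pultra} and the synchronization of different overlaps \cite{pvec}. It is usually enforced by a perturbation, as in \cite{cm} for non-convex models, and a perturbation may change the Gibbs state. For unperturbed models with convex covariance, Panchenko \cite{pchaos} proved chaos in temperature for a class of generic even mixtures. Aronow and Lopatto \cite{al} recently proved ultrametricity for all even mixtures, and chaos in temperature for the Sherrington--Kirkpatrick model at zero field. A stronger prediction is that violations of these properties have exponentially small probability (see \cite{fpv,rc}, \cite[Section 15.7]{tal} and the introduction of \cite{pvec}).

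In this paper we prove the stronger property for the analogical network, whose covariance is not convex. The main result is Theorem \ref{main}. It implies that, for every $\delta>0$ and all large $N$, three replicas at any noise level satisfy
\[
\E\Omega\big(|q_{23}|<\min(|q_{12}|,|q_{13}|)-\delta\big)\le e^{-N/C},
\]
and that two replicas at any two distinct noise levels satisfy
\[
\E\Omega\big(|q_{12}|+|p_{12}|>\delta\big)\le e^{-N/C}.
\]

The proof uses no formula for the free energy. If a value of the overlaps has subexponential cost, the replicas can be pinned there by a force too weak to enter the cavity equations, and these equations give the law of the local fields. On the other hand, the patterns have a strongly log-concave law when we condition on any subfamily of the replicas. We show that the two descriptions are compatible only if the overlaps form a tree.

The cavity description follows \cite{pbook,pvec,cm,aj}. The log-concavity of the disorder conditioned on replicas is a known device, see for instance \cite{lc1,lc2,lc3}. Reading ultrametricity from large exponential moments of cavity fields is an idea of \cite{al}, where it is combined with the Parisi formula. Our contribution is to apply log-concavity to subfamilies of a pinned system (Lemma \ref{concave}), and to classify the paths that pass this test.

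Section 2 defines the networks. Section 3 treats the internal energy and removes the exceptional noise levels of \cite{bg}. Section 4 describes the cavity fields of pinned replicas. Section 5 proves the constraints, and Section 6 is a summary.

\section{Definition of the networks}

There are $N$ neurons $\sigma_i=\pm1$ and $k$ patterns $\xi^\mu$, with independent standard Gaussian entries $\xi_i^\mu$. In order to compare different memories, we split the patterns into a fixed number of groups $I_1,\dots,I_T$, of sizes $k_\tau$, with $k_\tau/N\to\alpha_\tau\in(0,\infty)$. The load is $\alpha=\sum_\tau\alpha_\tau$.

Let $\rho$ be either the standard Gaussian law, or a symmetric law with compact support other than $\delta_0$. A \emph{network} is a nonzero vector $b\in[0,\infty)^T$. Under its prior $\rho_b$ the hidden units $z_\mu$ are independent, and for $\mu\in I_\tau$ the unit $z_\mu$ is $\sqrt{b_\tau}$ times a sample of $\rho$. The Boltzmann state is
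\begin{equation}
\omega_b(\sigma,dz)=\frac{e^{K(\sigma,z)}\rho_b(dz)}{Z_b(\xi)},\qquad
K(\sigma,z)=\frac1{\sqrt N}\sum_{i,\mu}\xi_i^\mu\sigma_iz_\mu .
\end{equation}
The local fields are $X_i=N^{-1/2}\sum_\mu\xi_i^\mu z_\mu$ and $Y_\mu=N^{-1/2}\sum_i\xi_i^\mu\sigma_i$.

For Gaussian $\rho$ the neurons have the Hebbian weight $\exp(\frac12\sum_\tau b_\tau\sum_{\mu\in I_\tau}Y_\mu^2)$. The case $T=1$, $b=\beta$ is the model of \cite{bg}, with a factor $\sqrt\beta$ absorbed in $z$. If $\rho$ is uniform on $\{-1,1\}$ we obtain the bipartite Sherrington--Kirkpatrick model.

Fix networks $b^1,\dots,b^n$, not necessarily distinct, built on the same $\xi$, and let $\Omega=\omega_{b^1}\times\dots\times\omega_{b^n}$. We write $\E$ for the average over the disorder and $\langle\cdot\rangle=\E\Omega(\cdot)$. The order parameters are
\begin{equation}
q_{ac}=\frac1N\sum_i\sigma_i^a\sigma_i^c,\qquad
p^\tau_{ac}=\frac1{k_\tau}\sum_{\mu\in I_\tau}z_\mu^az_\mu^c,\qquad
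p_{ac}=\sum_\tau\frac{\alpha_\tau}{\alpha}\,p^\tau_{ac}.
\end{equation}

Constants $C$ do not depend on $N$. An event is \emph{overwhelming} if its complement has probability at most $e^{-N/C}$ under $\E\Omega$, for large $N$. The operator norm bound $\|\xi\|\le C\sqrt N$ is an example.

For Gaussian $\rho$ we have $z^a_\mu=b^a_\tau Y^a_\mu+\sqrt{b^a_\tau}\,\zeta^a_\mu$, where the $\zeta_\mu^a$ are independent standard Gaussians, independent of the patterns and the neurons. Hence the overlaps have bounded moments, and they are bounded by a constant on an overwhelming event. The same representation shows that, for every $\delta>0$, the event
\begin{equation}\label{noise}
\Big|p^\tau_{ac}-b_\tau^a\Big(\delta_{ac}+\frac1{k_\tau}\sum_{\mu\in I_\tau}Y_\mu^az_\mu^c\Big)\Big|\le\delta
\end{equation}
is overwhelming.

\begin{lemma}\label{lc}
Under $\E\Omega$, condition on any subfamily of the replicas. The conditional law of $\xi$ has the following properties.
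\begin{enumerate}
\item[(i)] $\operatorname{Var}f\le E|\nabla f|^2$ for smooth $f$.
\item[(ii)] An $L$-Lipschitz function deviates from its mean by more than $u$ with probability at most $2e^{-u^2/2L^2}$.
\item[(iii)] The function $\theta\mapsto\log Ee^{\theta\cdot\xi}-|\theta|^2/2$ is concave.
\end{enumerate}
The same holds if $\rho_b$ is replaced by the uniform measure on a sphere.
\end{lemma}
\begin{proof}
The density with respect to the standard Gaussian law is proportional to $\exp\sum_a[K(\sigma^a,z^a)-\log Z_{b^a}(\xi)]$, the sum running over the subfamily. It is log-concave, because $K$ is linear in $\xi$ and $\log Z_b$ is convex. For such laws (i) is the Brascamp--Lieb inequality \cite{bl} and (ii) is classical \cite{led}. Every exponential tilt is a law of the same kind, so by (i) its covariance is at most the identity. This is (iii).
\end{proof}

\section{Self-averaging of the internal energy}

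We first extend the identities of \cite{bg} to every $\beta$. The concavity argument below is known for gauge-invariant spin glasses (see e.g.\ \cite{lc2}), and we adapt it to the radius of the hidden layer. The later sections do not depend on this one.

\begin{theorem}\label{everybeta}
Let $\rho$ be Gaussian, let $T=1$, and let all replicas have the same $b=\beta>0$. There is a bounded sequence $\bar p_N$ such that $|p_{11}-\bar p_N|\le\delta$ is overwhelming for every $\delta>0$. Moreover, for $s\ge2$ and every function $f$ of the overlaps of $s$ replicas with polynomial growth,
\begin{equation}\label{GG}
s\langle f\,q_{1,s+1}p_{1,s+1}\rangle-\langle f\rangle\langle q_{12}p_{12}\rangle-\sum_{l=2}^s\langle f\,q_{1l}p_{1l}\rangle\longrightarrow0 .
\end{equation}
\end{theorem}
\begin{proof}
Write $z=ru$ with $|u|^2=k$, and let
\[
S(r)=\log\sum_\sigma\int e^{rK(\sigma,u)}du ,
\]
where $du$ is the uniform probability on the sphere. Let $D=K(\sigma^1,u^1)-K(\sigma^2,u^2)$ for two replicas of this spherical system, with average $\langle\cdot\rangle_r$. Differentiation and Gaussian integration by parts give
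\[
\E S'(r)=\frac r2\langle|\nabla_\xi D|^2\rangle_r,\qquad \E S''(r)=\frac12\langle D^2\rangle_r .
\]
Condition on the two replicas. Multiply each vector $(\xi_i^\mu)_\mu$ by $\sigma^1_i\sigma^2_i$, and apply to it the reflection that exchanges $u^1$ and $u^2$. This preserves the conditional law of $\xi$ and changes the sign of $D$. So $D$ has conditional mean zero, and Lemma \ref{lc}(i) gives $\E S''\le\E S'/r$. In other words, $t\mapsto\E S(\sqrt t)$ is concave. It is also nondecreasing.

The Gibbs density of $t=p_{11}$ is proportional to $e^{NG(t)}$, where
\[
NG(t)=(k/2-1)\log t-\frac{kt}{2\beta}+S(\sqrt t).
\]
Choose $R>\beta$ such that $p_{11}\le R$ is overwhelming. On $(0,R]$ we have $(\E G)''\le-1/C$, and the maximizer $\bar p_N$ of $\E G$ is at least $\beta/2$ for large $N$. The function $S$ is $r\sqrt k$-Lipschitz in $\xi$ and $\|\xi\|\sqrt k$-Lipschitz in $r$. By Gaussian concentration on a finite grid, $\sup_{t\le R}|G-\E G|\le\eta$ is overwhelming for every $\eta>0$. Laplace's method gives the first claim.

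By \eqref{noise}, $K/k-(\bar p_N/\beta-1)$ then tends to zero in $L^2$. Integration by parts gives
\[
\frac1k\langle fK(\sigma^1,z^1)\rangle=\Big\langle f\Big(p_{11}+\sum_{l=2}^sq_{1l}p_{1l}-s\,q_{1,s+1}p_{1,s+1}\Big)\Big\rangle .
\]
Comparing this with the case $f=1$ proves \eqref{GG}.
\end{proof}

The choices $s=2$, $f=q_{12}p_{12}$ and $s=3$, $f=q_{23}p_{23}$ give the two quadratic identities of \cite{bg}. Their linear identity is a combination of these two.

\section{Properties of the cavity fields}

We begin by recalling the Parisi recursion for a single site.

To each $y\in[0,1]$ we attach two \emph{times} $y<y+$, both of \emph{level} $y$. A \emph{path} is a nondecreasing left-continuous map $\Lambda$ from $[0,1]$ to the positive semidefinite $n\times n$ matrices, with $\Lambda(0)=0$, together with a terminal value $\Lambda(1+)\succeq\Lambda(1)$. For $y<1$, $\Lambda(y+)$ is the right limit. Let $X$ be the centered Gaussian process with independent increments and $\operatorname{Cov}X(t)=\Lambda(t)$, and let $E$ be its expectation.

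Let $\nu$ be a product of $n$ symmetric laws with compact support, and put $\varphi(h)=\log\int e^{s\cdot h}\nu(ds)$. For a step path, set $\Phi(1+,\cdot)=\varphi$, keep $\Phi$ constant in time between jumps, and at a jump put
\begin{equation}\label{rec}
\Phi(y,h)=\frac1y\log E\exp\big(y\,\Phi(y+,\,h+X(y+)-X(y))\big),
\end{equation}
read as a plain expectation if $y=0$. Tilt each increment by the normalized exponential in \eqref{rec}, and finally sample a spin $s$ in the field $X(1+)$. This gives a Markov process, with expectation $\bE$. Summation by parts shows that, given $X(t)=h$ at a time of level $y$, the future of $X$ and the spin have density
\begin{equation}\label{dens}
\exp\Big(s\cdot X(1+)-y\,\Phi(t,h)-\int_y^1\Phi(v,X(v))\,dv\Big)
\end{equation}
with respect to the Gaussian law times $\nu$. Differentiating \eqref{rec}, with $m_t=\nabla\Phi(t,\cdot)$, we get $m_t(h)=\bE[s\mid X(t)=h]$ and
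\begin{equation}\label{hess}
\nabla^2\Phi(t,h)=\bE\Big[ss^{\top}-\int_y^1m_vm_v^{\top}dv-y\,m_tm_t^\top\,\Big|\,X(t)=h\Big].
\end{equation}
Under $\bE$, the symbol $m_v$ stands for $m_v(X(v))$.

A general path is a uniform limit of step paths, along which $\Phi$ converges uniformly by Guerra's Lipschitz bound \cite{guerra,pvec}. Formulas \eqref{dens} and \eqref{hess} pass to the limit. We shall use the following consequences.

\begin{enumerate}
\item[(P1)] $\Phi(t,\cdot)$ is even and convex, and $|\Phi-\varphi|\le C$. The Hessian \eqref{hess} dominates the conditional mean of $\nabla^2\varphi(X(1+))$, so it is positive definite on the coordinates where $\nu$ is not $\delta_0$.
\item[(P2)] Under $\bE$, the support of $X(t)$ is the range $\ran\Lambda(t)$, and $X(0+)$ keeps its Gaussian law. By \eqref{dens} and (P1), given $X(t)=h$, each exponential moment of $X(1+)-h$ is bounded uniformly in $h$.
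\item[(P3)] Suppose that $\Lambda(u)-\Lambda(t)$ is block diagonal for all $u\ge t$, with fixed blocks $D$. Then $\Phi(u,h)=\sum_D\Phi_D(u,h_D)$ for $u\ge t$, and the blocks evolve independently given $X(t)$.
\end{enumerate}

For Ising spins, that is for $\nu$ uniform on $\{-1,1\}^n$, we need two tail bounds. The quantity $1-m_{t,a}(h)$ is the conditional mean of $2/(1+e^{2X_a(1+)})$, so (P2) gives
\begin{equation}\label{tail}
C^{-1}e^{-2h_a}\le1-m_{t,a}(h)\le Ce^{-2h_a}\qquad\text{whenever }h_a\ge0 .
\end{equation}
Next, for a sign vector $\eps$ we can write $\Phi(t,h)=\eps\cdot h+\mathrm{const}(t)+\mathcal R(t,h)$, where, for every index $c$,
\begin{equation}\label{rem}
C^{-1}\min(1,e^{-2\eps_ch_c})\le \mathcal R(t,h)\le C\sum_de^{-2\eps_dh_d}.
\end{equation}
Indeed $\mathcal R(1+,h)=\sum_d\log(1+e^{-2\eps_dh_d})$, and in \eqref{rec} the linear term only shifts the mean of the increment. By Jensen's inequality, $\mathcal R(t,h)$ lies between $E\mathcal R(1+,h+G)$ and $\log Ee^{\mathcal R(1+,h+G)}$, for a Gaussian vector $G$ with bounded mean and covariance.

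Finally, let $U=(U_{ll'})$ be the ultrametric overlap array of the Ruelle cascade for which $U_{12}$ is uniform on $[0,1]$ \cite{bs,pbook}. By the Ghirlanda--Guerra identities,
\begin{equation}\label{three}
\begin{split}
2E[f(U_{13},U_{23})\mid U_{12}=y]={}&\int_0^yf(v,v)\,dv+yf(y,y)\\
&+\int_y^1[f(y,v)+f(v,y)]\,dv .
\end{split}
\end{equation}
Given $U$, the \emph{branching process} $(X^l,s^l)_l$, with expectation $\bE_U$, consists of copies of the tilted process. Copies $l$ and $l'$ agree up to time $U_{ll'}$ and continue independently. Its density with respect to the branching Gaussian process is the product over $l$ of \eqref{dens}, taken at $t=\max_{l'<l}U_{l'l}$, and at $t=0$ for $l=1$.

\medskip

We now return to the networks. Let $M=(q,p^1,\dots,p^T)$ be the collection of overlap matrices of the $n$ replicas. A value $\bar M$ is \emph{accessible} if
\[
\limsup_{N\to\infty}\frac1N\log\E\Omega(|M-\bar M|<\delta)=0\qquad\text{for all }\delta>0 .
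\]
Given paths $Q$ and $P$, we put, at a time $t$ of level $y$,
\[
\chi(t)=Q(1+)-\int_y^1Q-yQ(t),\qquad B(t)=P(1+)-\int_y^1P-yP(t).
\]

\begin{proposition}\label{cavity}
Let $\bar M$ be accessible. There are paths $Q,P^1,\dots,P^T$, whose terminal values form $\bar M$, with the following properties. In (a) and (c) the single site has Ising spins and the path $\Lambda=\sum_\tau\alpha_\tau P^\tau$.
\begin{enumerate}
\item[(a)] $Q(t)=\bE\, m_tm_t^\top$ for $t\le1$, and $Q(1+)=\bE\, ss^\top$.
\item[(b)] Fix $\tau$, and write $P=P^\tau$ and $\mathsf b=\operatorname{diag}(b^1_\tau,\dots,b^n_\tau)$. If $\rho$ has compact support, then $P$ satisfies the equations in (a) for the single site with path $Q$ and with the prior of a hidden unit of $I_\tau$. If $\rho$ is Gaussian, then, for $t\le1$ of level $y$,
\begin{align}
P(1+)&=\mathsf b\Big(I+Q(1+)P(1+)-\int_0^1QP\Big),\label{id1}\\
P(t)&=\mathsf b\Big(\chi(t)P(t)+Q(t)B(t)+yQ(t)P(t)-\int_0^yQP\Big).\label{id2}
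\end{align}
\item[(c)] Let $A$ be a finite set of pairs $(l,a)$, let $X_A=(X^l_a(1+))_{(l,a)\in A}$, and let $\Sigma_A$ be the covariance of $X_A$ before tilting. For almost every $U$, the function
\begin{equation}\label{laplace}
\theta\longmapsto\log\bE_U\big[e^{\theta\cdot X_A};\ s^l_a=1\text{ for all }(l,a)\in A\big]-\tfrac12\theta^\top\Sigma_A\theta
\end{equation}
is concave.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Pinning.} Along a subsequence there are $\delta_N\to0$, with $\delta_N\ge N^{-1/2}$, such that $\E\Omega(|M-\bar M|<\delta_N)\ge e^{-\delta_NN}$. Put $\lambda_N=\delta_N^{1/4}$ and
\[
w=\mathbf 1\{p^\tau_{aa}\le R\text{ for all }a,\tau\}\,\exp(-\lambda_NN|M-\bar M|).
\]
Here $R>|\bar M|+1$, and $R$ is so large that the indicator is identically one if $\rho$ has compact support.

Since $w\le1$ and $\E\Omega(w)\ge e^{-2\delta_NN}$, the event $\Omega(w)\ge\frac12e^{-2\delta_NN}$ has probability at least $\frac12e^{-2\delta_NN}$. The function $\log\Omega(w)$ is $O(\sqrt N)$-Lipschitz on a convex set $\|\xi\|\le C\sqrt N$ whose complement has probability at most $e^{-N}$. Gaussian concentration for a Lipschitz extension gives
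\[
\Omega(w)\ge e^{-C\lambda_N^2N}\qquad\text{with probability tending to one.}
\]

Let $H$ be an independent centered Gaussian field on the $n$-tuples of configurations, with variance at most $N^{3/4}\le\lambda_N^2N$. Let $\Omega'$ be the probability measure proportional to $we^H\Omega$. By Jensen's inequality, $\Omega(we^H)\ge e^{-C\lambda_N^2N}$ with probability tending to one. Also $\E\Omega(we^H\mathbf 1_{\mathcal A})\le e^{\lambda_N^2N}\E\Omega(w\mathbf 1_{\mathcal A})$ for any event $\mathcal A$ not involving $H$, and similarly for several independent samples, which we call \emph{copies}. It follows that
\begin{equation}\label{transfer}
\begin{gathered}
\text{under $\E\Omega'$, $M\to\bar M$ in probability, and overwhelming events}\\
\text{for finitely many copies have probability tending to one.}
\end{gathered}
\end{equation}

\step{The cascade.} Remove two neurons. If $\rho$ has compact support, remove also one hidden unit from each group. Define $\Omega^-$ like $\Omega'$, omitting these variables from $K$ and from the overlaps. The omitted terms of $K$ are $O(\sqrt N)$ on the support of $w$ when $\|\xi\|\le C\sqrt N$. So the argument above also gives $M\to\bar M$ under $\E\Omega^-$, uniformly in the choice of $H$. The logarithm of the partition function of $\Omega^-$ has fluctuations $O(\sqrt N)$, by Gaussian concentration.

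Let $M^{ll'}$ be the collection of overlap matrices between copies $l$ and $l'$. These are Gram matrices of vectors of bounded norm. Under the two conditions just checked, the perturbation, ultrametricity and synchronization theorems (\cite[Chapters 2 and 3]{pbook}, \cite{pultra}, \cite[Theorems 3 and 4]{pvec}) give the following. One can choose $H$ with covariance $N^{3/4}\psi_N(M^{12})$, where $|\psi_N|\le1$ and the $\psi_N$ are uniformly Lipschitz, so that along a subsequence the array $(M^{ll'})_{l\ne l'}$ under $\E\Omega^-$ converges in law to
\[
\big(Q(U_{ll'}),P^1(U_{ll'}),\dots,P^T(U_{ll'})\big)_{l\neq l'}
\]
for some paths. These are bounded above by the corresponding matrices of $\bar M$, which we take as terminal values. We use the same $\psi_N$ in $\Omega'$.

\step{The cavity step.} Restoring the removed variables changes $\log w$ by $O(\lambda_N)$ and the covariance of $H$ by $O(N^{-1/4})$. Their couplings to one another are $O(N^{-1/2})$. These changes affect the averages of bounded functions by $o(1)$; for $H$ this follows by Gaussian interpolation.

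Thus $\Omega'$ may be replaced by $\Omega^-$ reweighted with one factor $e^{s\cdot X}\nu(ds)$ for each removed variable. The fields $X$ are independent Gaussian fields, independent of $\Omega^-$. Their covariance is $\sum_\tau (k_\tau/N)p^\tau$ for a neuron and $q$ for a hidden unit.

The joint law of overlaps, fields and spins after such a reweighting depends continuously on the law of the original array \cite[Section 1.3]{pbook}. For step paths it is given by the invariance of the cascades (\cite{bs}, \cite[Theorem 4.4]{pbook}): the array keeps its law, and the increments are independent of the weights and tilted as in \eqref{rec}. We approximate by step paths and conclude that the array has the same limit under $\E\Omega'$. Given $U$, the removed variables and their fields converge to the spins and terminal fields of \emph{independent} branching processes.

Now $\E\Omega'$ is symmetric in the neurons. Hence $q^{12}$ and $\sigma_1^1(\sigma_1^2)^\top$ have the same average against any function of $M^{12}$, where $\sigma^l_1\in\{-1,1\}^n$ is the first neuron of copy $l$. The function $\bE\, m_ym_y^\top$ is constant on every interval where the paths are constant. This proves (a) for almost every level, and then for all $t\le1$ by one-sided limits. A single copy gives the terminal equation. The compact case of (b) is proved in the same way.

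\step{Gaussian hidden units.} Neither $w$ nor $H$ depends on $\xi$. Write $p^{ll'}$ for the overlap matrix of group $\tau$ between two copies. For bounded continuous $f=f(M^{12})$, integration by parts in $\xi$ gives
\[
\E\Omega'\Big(\frac f{k_\tau}\sum_{\mu\in I_\tau}Y^1_\mu (z^2_\mu)^\top\Big)
=\E\Omega'\big(f\,(q^{11}p^{12}+q^{12}p^{22}-2q^{13}p^{32})\big).
\]
With $z^1_\mu$ in place of $z^2_\mu$ and $f=1$, the bracket becomes $q^{11}p^{11}-q^{12}p^{21}$. We insert these in \eqref{noise}, which applies by \eqref{transfer}, and evaluate the limit with \eqref{three}. This gives \eqref{id1} and \eqref{id2}. As before, we use that both sides of \eqref{id2} are constant where the paths are constant.

\step{Concavity.} Let $\mathcal I$ be the set of sites at which all the replicas listed in $A$ have spin $+1$. Let $X_{i,A}$ be the vector of their local fields at site $i$, and put $\mu_N=N^{-1}\sum_{i\in\mathcal I}\delta_{X_{i,A}}$.

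Under the \emph{unpinned} measure, condition on the replicas in $A$ only. By permutation symmetry, the $X_{i,A}$ with $i\in\mathcal I$ have a common conditional law $\nu_N$. Let $\Sigma_N$ be the Gram matrix of the vectors $z/\sqrt N$ of these replicas. By Lemma \ref{lc}(iii), $(\Sigma_N,\nu_N)$ belongs to the set $\mathcal C$ of pairs $(\Sigma,\nu')$ for which
\[
\theta\longmapsto\log\int e^{\theta\cdot x}\nu'(dx)-\tfrac12\theta^\top\Sigma\theta
\]
is finite and concave. The set $\mathcal C$ is closed: its laws are sub-Gaussian about their means, so weak convergence forces convergence of the Laplace transforms.

Let $f$ be bounded and Lipschitz. When the overlaps are bounded, $\mu_N(f)$ is an $O(N^{-1/2})$-Lipschitz function of $\xi$. By Lemma \ref{lc}(ii), the event $|\mu_N(f)-\mu_N(1)\nu_N(f)|\le\delta$ is overwhelming. Here $\nu_N$ is a fixed function of the replicas. By \eqref{transfer}, the event has probability tending to one under $\E\Omega'$ as well.

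Under $\E\Omega'$, the two cavity neurons give the limits of the first two moments of $\mu_N(f)$, jointly with the array. Since they are independent given $U$, the variable $\mu_N(f)$ converges in law, jointly with the array, to
\[
\mu_U(f)=\bE_U[f(X_A);\ s^l_a=1\text{ on }A],
\]
which is a function of the limiting array. Also $\mu_U(1)>0$. So $(\Sigma_N,\nu_N)$ converges in law to $(\Sigma_A,\mu_U/\mu_U(1))$, and this pair lies in $\mathcal C$ almost surely.
\end{proof}

For $n=1$, equation \eqref{id1} has the form of the first noise-dependent identity of \cite{bg}. From now on we work with the paths of Proposition \ref{cavity}, and write $V_t=\ran\Lambda(t)$ and $W_t=\ran Q(t)$. The next lemma collects what we need about the hidden units.

\begin{lemma}\label{hidden}
For $0<t\le1$ there are odd $C^1$ maps $g^\tau_t:\R^n\to\R^n$ such that:
\begin{enumerate}
\item[(i)] $g_t^\tau(W_t)\subset V_t$, and $\sum_\tau\nabla g_t^\tau(0)$ is positive definite. In particular $\dim W_t\le\dim V_t$.
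\item[(ii)] $P^\tau(0+)$ is the covariance of $g^\tau_{0+}(Y)$, where $Y$ is centered Gaussian with covariance $Q(0+)$.
\item[(iii)] If the increments of $Q$ after $t$ are block diagonal, then each block of $g_t^\tau(h)$ depends only on the same block of $h$.
\end{enumerate}
For Gaussian $\rho$, in the notation of Proposition \ref{cavity}(b), $g^\tau_t(h)=B(t)h$ and
\begin{equation}\label{dyson}
B(t)=\mathsf b\,(I+\chi(t)B(t)).
\end{equation}
\end{lemma}
\begin{proof}
For compactly supported $\rho$, let $g_t^\tau$ be the function $m_t$ of the hidden single site. The claims follow from Proposition \ref{cavity}(b) and (P1)--(P3), since every index $a$ has $b^a_\tau>0$ for some $\tau$.

Let $\rho$ be Gaussian. Denote the bracket in \eqref{id2} by $S(t)$, and put $S(1+)=Q(1+)P(1+)-\int_0^1QP$. For any two paths,
\[
S(1+)-\int_y^1S-yS(t)=\chi(t)B(t).
\]
At $t=1$ this is a direct expansion. For step paths, at a jump of level $x$ both sides change by $-x[\chi(x)\Delta P+\Delta Q\,B(x+)]$. The general case follows by approximation. Together with \eqref{id1} and \eqref{id2}, this gives \eqref{dyson}.

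The matrix $B=B(t)$ is symmetric and positive semidefinite. By \eqref{dyson} it vanishes outside the block of indices with $b^a_\tau>0$, and on that block it is the inverse of $\mathsf b^{-1}-\chi$. This proves (iii) and the positive definiteness in (i). At $t=0+$, equation \eqref{id2} becomes $P=BQB$, which is (ii).

Finally, let $\Lambda(t)v=0$. Then $P(u)v=0$ for all $u\le t$, and \eqref{id2} gives $\mathsf bQ(t)Bv=0$. Hence $(Bv)^\top Q(t)Bv=0$, so $v$ is orthogonal to $BW_t$. This shows $BW_t\subset V_t$.
\end{proof}

We now extract an elementary consequence of the concavity of \eqref{laplace}.

\begin{lemma}\label{concave}
Let $y\in(0,1]$, $h\in V_y$ and $\Gamma(v)=\Lambda(v)-\Lambda(y)$. For every index $a$, the function
\begin{equation}\label{F}
F(r)=\sum_{c\ne a}|h_c+r\Gamma_{ca}(1+)|-\int_y^1\sum_c|h_c+r\Gamma_{ca}(v)|\,dv
\end{equation}
is concave on $\R$.
\end{lemma}
\begin{proof}
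Write $h=\Lambda(y)\theta$. By left continuity it suffices to treat almost every $y$. By \eqref{three}, the event $U_{13}=U_{23}=y$ has positive probability given $U_{12}=y$. So we may apply Proposition \ref{cavity}(c) to three copies that all branch at $y$.

Let $A$ consist of $(1,a)$ and of all the indices of copies $2$ and $3$. Give the three copies the parameters
\[
\theta^1=re_a,\qquad\theta^2=\theta+ue_a,\qquad\theta^3=-(r+u)e_a .
\]
By the Cameron--Martin formula, the exponential and the quadratic term in \eqref{laplace} together amount to a shift of the Gaussian process inside the density. The shift is $\Lambda(v)\theta$ for $v\le y$, and $h+\Gamma(v)\theta^l$ on branch $l$ for $v>y$. The spins outside $A$ are summed, and give the factors $\cosh X^1_c(1+)$ for $c\ne a$.

Multiply all the parameters by $L$, divide \eqref{laplace} by $L$, and let $L\to\infty$. By (P1), $\Phi(v,\cdot)$ is within a constant of the $\ell^1$ norm, and the Gaussian fluctuations contribute $O(1)$ before the division. Up to a term affine in $r$, the limit is
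\[
F(r)-\int_y^1\sum_c|h_c-(r+u)\Gamma_{ca}(v)|\,dv ,
\]
which is therefore concave in $r$. As $u\to\infty$, the last integral, minus its value at $r=0$, converges to a linear function of $r$.
\end{proof}

\section{Constraints}

Let $\mathcal H$ be the closed set of pairs $(q,p)$ of symmetric $n\times n$ matrices with the following three properties.
\begin{itemize}
\item \emph{Chaos.} If $b^a\ne b^c$, then $q_{ac}=p_{ac}=0$.
\item \emph{Positivity.} There are signs $\eps_1,\dots,\eps_n$ such that $\eps_a\eps_cq_{ac}\ge0$ and $\eps_a\eps_cp_{ac}\ge0$ for all $a,c$.
\item \emph{Joint ultrametricity.} Any three distinct indices can be labelled $a,c,d$ in such a way that
\[
|q_{ad}|=|q_{cd}|\le|q_{ac}|\qquad\text{and}\qquad|p_{ad}|=|p_{cd}|\le|p_{ac}| .
\]
\end{itemize}

\begin{theorem}\label{main}
Let $\rho$ and $\alpha_1,\dots,\alpha_T$ be as in Section 2, and let $b^1,\dots,b^n$ be any networks. For every $\delta>0$ there is $C<\infty$ such that, for all large $N$,
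\[
\E\Omega\big(\operatorname{dist}((q,p),\mathcal H)\ge\delta\big)\le e^{-N/C}.
\]
\end{theorem}
\begin{proof}
The overlaps are bounded on an overwhelming event, and every inaccessible point has a neighborhood of exponentially small probability. By compactness, it suffices to take an accessible $\bar M$ and to show that its paths satisfy $(Q(1+),\Lambda(1+)/\alpha)\in\mathcal H$.

\step{Step 1: $V_t$ is spanned by sign vectors.} Fix a time $0<t\le1$. Call $a$ \emph{silent} if $\Lambda_{aa}(t)=0$. Put two non-silent indices $a,c$ in the same \emph{class} if the coordinates $h_a$ and $h_c$ are proportional on $V_t$. If there are $J$ classes, then $\dim V_t\le J$.

By Proposition \ref{cavity}(a) and (P2), $m_t(V_t)\subset W_t$. Let $\pi$ be the projection on the non-silent coordinates. If $h\in V_t$ and no non-silent coordinate of $h$ vanishes, then \eqref{tail} gives $\pi m_t(Lh)\to\operatorname{sign}(\pi h)$ as $L\to\infty$. So this sign vector lies in $\pi W_t$.

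The classes define $J$ distinct hyperplanes of $V_t$. Crossing the hyperplane of a class $D$ at a generic point reverses exactly the signs in $D$. Taking the difference, we find in $\pi W_t$ a vector $\eps_D$ with entries $\eps_d=\pm1$ on $D$ and zero elsewhere. With Lemma \ref{hidden}(i) we get
\[
J\le\dim\pi W_t\le\dim W_t\le\dim V_t\le J .
\]
Hence the $\eps_D$ span $\pi W_t$, and for $h\in V_t$ the number $\eps_dm_{t,d}(h)$ does not depend on $d\in D$.

Since $\dim V_t=J$, there is $h\in V_t$ with support exactly $D$. Applying \eqref{tail} to $Lh$ and comparing the rates of decay, we see that $|h_d|$ is constant on $D$ and that $h$ is a multiple of $\eps_D$. Thus the $\eps_D$ span $V_t$.

Write $a\sim_tc$ if $a$ and $c$ are both silent or belong to the same class. Equivalently, $\Lambda(t)$ annihilates $e_a-e_c$ or $e_a+e_c$. At $t=0$ all indices are silent. The partition becomes finer as $t$ grows, and for each pair there is a last time $t_{ac}\le1$ at which $a\sim_tc$.

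Now take $h=\eps_D$ in Lemma \ref{concave}, for a class $D$ at time $y\in(0,1]$, and put $\gamma_d(v)=\eps_d\Gamma_{da}(v)$. The terms of \eqref{F} outside $D$ are multiples of $|r|$. For $\kappa\ne0$, the slope of $F$ cannot jump upwards at $r=-1/\kappa$. This is the counting inequality
\begin{equation}\label{count}
\#\{d\in D\setminus\{a\}:\gamma_d(1+)=\kappa\}\le\sum_{d\in D}\operatorname{Leb}\{v\in(y,1]:\gamma_d(v)=\kappa\}.
\end{equation}
Taking instead $y=1$ and $h=0$ in Lemma \ref{concave}, we find that
\begin{equation}\label{last}
\Lambda(1+)-\Lambda(1)\quad\text{is diagonal.}
\end{equation}

\step{Step 2: separated indices evolve independently.} We claim that
\begin{equation}\label{frozen}
a\not\sim_tc\quad\Longrightarrow\quad\Lambda_{ac}(u)=\Lambda_{ac}(t)\ \text{ for all }u\ge t .
\end{equation}
By taking right limits, it suffices to treat $t=y\in(0,1]$. The space $V_y$ is constant on each of finitely many intervals $(x',x]$, and we proceed downwards through them. Assume the claim at all levels above $x$. One of the two indices is non-silent, so we may suppose that $c$ lies in a class $D$ and that $a\notin D$.

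At $y=x$, the inductive hypothesis gives $\gamma_d(v)=\gamma_d(1+)$ for all $v>x$ and $d\in D$. If $j$ is the left side of \eqref{count}, then $j\le(1-x)j$, so $j=0$ for every $\kappa\neq0$. Thus each $\Lambda_{da}$ is constant from time $x$ on.

Now let $y\in(x',x)$. For $v\le x$ we have $\Lambda(v)e_a\in V_x$, so $\gamma_d(v)$ does not depend on $d\in D$. By what we have just proved, this remains true for $v>x$. If the common value $\gamma_d(1+)$ were nonzero, \eqref{count} would give $|D|\le(1-y)|D|$. This proves \eqref{frozen}.

Therefore (P3) applies at time $t$ to the blocks of $\sim_t$. For $h\in V_t$, the silent coordinates of $m_t(h)$ vanish, since they are odd functions of the silent coordinates of $h$. Hence $m_t(V_t)\subset V_t$, so $W_t\subset V_t$. By Step 1,
\begin{equation}\label{VW}
W_t=V_t .
\end{equation}
By (P3) and Proposition \ref{cavity}(a), the increments of $Q$ after $t$ are block diagonal as well.

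\step{Step 3: a class belongs to a single network.} Let $D$ be a class at time $t$, and fix $\tau$. Suppose first that $\rho$ has compact support. Then $g_t^\tau(L\eps_D)\in V_t$. By (P2), as $L\to\infty$, its coordinate $d\in D$ tends to $\eps_d\sqrt{b^d_\tau}\max\operatorname{supp}\rho$. So $b^d_\tau$ is constant on $D$.

Suppose next that $\rho$ is Gaussian. By \eqref{hess}, $\chi(t)=\bE\nabla^2\Phi(t,X(t))$. This matrix preserves $V_t$, because $m_t(V_t)\subset V_t$. The matrix $B(t)$ preserves $V_t$ too, by Lemma \ref{hidden}(i) and \eqref{VW}. By \eqref{dyson}, $(I+\chi B)h=0$ implies $Bh=0$, and then $h=0$. So $I+\chi B$ maps $V_t$ onto itself, and \eqref{dyson} gives $\mathsf bV_t\subset V_t$. Again $b^d_\tau$ is constant on $D$.

\step{Step 4: a jump that separates two indices does not correlate them.} Let $x\in[0,1)$ and $\Delta=\Lambda(x+)-\Lambda(x)$. We claim that
\begin{equation}\label{jump}
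a\sim_xc,\quad a\not\sim_{x+}c\quad\Longrightarrow\quad\Delta_{ac}=0 .
\end{equation}
Only finitely many levels $x$ are concerned, and we again proceed downwards. Suppose that $\Delta_{ac}\ne0$, and label the pair so that $\Delta_{aa}\ge\Delta_{cc}$. Let $D_a$ be the class of $a$ at time $x+$, with signs chosen so that $\eps_a=1$.

For $d\in D_a\setminus\{a\}$, the entry $\eps_d\Lambda_{da}$ equals $\Lambda_{aa}$ up to time $t_{ad}\ge x+$. It is constant afterwards, by \eqref{last}, \eqref{frozen} and the inductive hypothesis. Hence
\begin{equation}\label{own}
\eps_d\Lambda_{da}(v)\ge\Lambda_{aa}(x+)\qquad\text{for all }d\in D_a\text{ and }v\ge x+ .
\end{equation}
There are three cases.

\step{Case A: $x>0$, and $a,c$ lie in a class $D$ at time $x$.} Put $\kappa=\eps_c\Delta_{ac}$. Then $\kappa\le\Delta_{aa}$, and equality would give $\Delta(e_a-\eps_ce_c)=0$, hence $a\sim_{x+}c$. So $\kappa<\Delta_{aa}$.

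Apply \eqref{count} at $y=x$. By \eqref{own}, the indices of $D_a$ contribute to neither side. For the other $d\in D$, the function $\gamma_d$ is constant after $x$, by \eqref{frozen}. We obtain $j\le(1-x)j$, where $j\ge1$ because $c$ is counted. This is impossible.

\step{Case B: $x>0$, and $a,c$ are silent at time $x$.} As in Case A, $0<|\Delta_{ac}|<\Delta_{aa}$. By \eqref{frozen}, the entries of $\Lambda$ between the indices silent at $x$ and the others vanish at all times. By (P3) we may discard the others, and so assume that $\Lambda(x)=0$.

Use Proposition \ref{cavity}(c) with $A=\{(1,a)\}$, and let $\ell(r)$ be the concave function \eqref{laplace}. Put $X^r(v)=X(v)+r\Lambda(v)e_a$. On each block $D\ne D_a$ of $\sim_{x+}$, this shift is constant from time $x+$ on. We can therefore integrate out the future of these blocks, using that \eqref{dens} has total mass one. The Cameron--Martin formula gives
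\begin{align*}
e^{\ell(r)}=\mathrm{const}\cdot E\exp\Big(&X^r_a(1+)+\sum_{d\in D_a\setminus\{a\}}\log\cosh X^r_d(1+)\\
&-\int_x^1\Phi_{D_a}(v,X^r(v))\,dv+x\sum_{D\ne D_a}\Phi_D(x+,X^r(x+))\Big).
\end{align*}
On each class $D\neq D_a$, the vector $\Delta e_a$ is a multiple of $\eps_D$. Call $D$ \emph{moving} if the multiple is nonzero, and orient $\eps_D$ so that it is positive. The class of $c$ is moving. Use the decomposition \eqref{rem} on $D_a$ and on the moving classes. Up to an affine function of $r$, we obtain $\ell(r)=\log\tilde Ee^{\Xi_r}$, where
\begin{align*}
\Xi_r={}&x\sum_{D\text{ moving}}\mathcal R_D(x+,X^r(x+))+\sum_{d\in D_a\setminus\{a\}}\log\big(1+e^{-2\eps_dX_d^r(1+)}\big)\\
&-\int_x^1\mathcal R_{D_a}(v,X^r(v))\,dv .
\end{align*}
Here $\tilde E$ is the Gaussian law tilted by the linear terms and by the blocks that do not move. It does not depend on $r$, and under it each exponential moment of $X(v)$ is bounded uniformly in $v$.

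As $r\to+\infty$, $\Xi_r\to0$ in probability, by \eqref{rem} and \eqref{own}. Also $\Xi_r\le C(1+|X(x+)|+|X(1+)|)$ for $r\ge0$, by (P1). So $\log\tilde Ee^{\Xi_r}\to0$. A concave function on $\R$ that tends to zero at $+\infty$ is nonpositive. On the other hand, Jensen's inequality, \eqref{rem} and \eqref{own} give
\[
\log\tilde Ee^{\Xi_r}\ge\tilde E\,\Xi_r\ge C^{-1}e^{-2r|\Delta_{ac}|}-Ce^{-2r\Delta_{aa}},
\]
which is positive for large $r$. This is a contradiction.

\step{Case C: $x=0$.} Here we use a contraction argument of the kind familiar from the study of chaos \cite{chen}. Let $\varrho$ and $\varrho'$ be the correlation coefficients of the pair $(a,c)$ in $\Lambda(0+)$ and in $Q(0+)$. The two indices lie in different classes, so $0<|\varrho|<1$.

By Step 2, $m_{0+,a}(X(0+))$ is a function of $X_a(0+)$ alone. This function is odd, bounded and nonzero, hence not linear. The same holds for $c$. Let $(u_j)$ and $(u'_j)$ be the Hermite coefficients of these two functions, normalized in $\ell^2$. Then $|u_1u'_1|<1$, and Proposition \ref{cavity}(a) gives
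\[
|\varrho'|=\Big|\sum_{j\text{ odd}}u_ju_j'\varrho^j\Big|\le|\varrho|\big(|u_1u_1'|+\varrho^2(1-|u_1u_1'|)\big)<|\varrho| .
\]
By \eqref{VW} and Lemma \ref{hidden}(ii),(iii), $P^\tau_{ac}(0+)$ is likewise the covariance of an odd function of $Y_a$ and an odd function of $Y_c$. The same expansion gives
\[
|P^\tau_{ac}(0+)|\le|\varrho'|\big(P^\tau_{aa}(0+)P^\tau_{cc}(0+)\big)^{1/2}.
\]
Summing over $\tau$ with weights $\alpha_\tau$ and using the Cauchy--Schwarz inequality, we get $|\varrho|\le|\varrho'|$. This contradiction completes the proof of \eqref{jump}.

\step{Step 5: the tree.} By \eqref{last}, \eqref{frozen} and \eqref{jump}, each off-diagonal entry $\Lambda_{ac}$ is constant from time $t_{ac}$ on. Fix $a\ne c$ and put $t=t_{ac}$. Place two distinct indices $d,d'$ in the same block when $t_{dd'}>t$. The increments of $\Lambda$ after $t$ are block diagonal, and $a,c$ lie in different blocks. So (P3) and Proposition \ref{cavity}(a) give $Q_{ac}(1+)=Q_{ac}(t)$.

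Classes only split as time grows, and they inherit their relative signs. We may therefore choose one sign $\eps_a$ for each index, valid at all times. With \eqref{VW} we obtain, for $a\neq c$,
\begin{equation}\label{tree}
Q_{ac}(1+)=\eps_a\eps_c\,Q_{aa}(t_{ac}),\qquad\Lambda_{ac}(1+)=\eps_a\eps_c\,\Lambda_{aa}(t_{ac}).
\end{equation}
This proves positivity. If $b^a\ne b^c$, then by Step 3 both indices are silent at $t_{ac}$, so both entries vanish. This proves chaos. Finally, each $\sim_t$ is an equivalence relation, so any three indices can be labelled with $t_{ad}=t_{cd}\le t_{ac}$. Joint ultrametricity follows from \eqref{tree}, since the diagonal entries of the paths are nondecreasing.
\end{proof}

We spell out the consequences for the network of \cite{bg}.

\begin{corollary}
Consider the Hopfield network with Gaussian patterns, at any load $\alpha>0$ and any $\beta>0$. For every $\delta>0$ the following events are overwhelming.
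\begin{enumerate}
\item[(i)] For three replicas at $\beta$: $|q_{23}|\ge\min(|q_{12}|,|q_{13}|)-\delta$ and $q_{12}q_{23}q_{31}\ge-\delta$, the same two inequalities for $p$, and $q_{12}p_{12}\ge-\delta$.
\item[(ii)] For one replica at $\beta$ and one at any positive $\beta'\ne\beta$: $|q_{12}|+|p_{12}|\le\delta$.
\item[(iii)] For one replica of the network and one of the network that stores $\lfloor\eta N\rfloor$ further patterns, with any fixed $\eta>0$: $|q_{12}|\le\delta$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (i) and (ii), apply Theorem \ref{main} with $T=1$, recalling that the overlaps are bounded on an overwhelming event. For (iii), take $T=2$, $b^1=(\beta,0)$ and $b^2=(\beta,\beta)$.
\end{proof}

By Markov's inequality, with overwhelming probability, restricting the replicas to the complement of one of these events lowers the logarithm of their partition function by at least $N/C$. The order $N$ cannot be improved, since every neural configuration has weight at least $e^{-C'N}$ when $\|\xi\|\le C\sqrt N$.

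\section{Summary}

We have shown that the overlaps of the analogical network obey rigid constraints on the scale of the free energy. Replicas of one network lie, up to signs, on a tree shared by the neural and the hidden overlap. Replicas of different networks are asymptotically orthogonal, however small the fixed difference in noise or in load. The proof also covers bounded symmetric hidden units, and the identities of \cite{bg} hold with no exceptional noise level.

Two limits of the method should be noted. The constant in Theorem \ref{main} comes from compactness, so we do not obtain the size of the cost as a function of $\delta$ or of $\beta-\beta'$. The Gaussian law of the patterns is used in an essential way. For binary patterns we do not expect exponential chaos in the retrieval region, where two replicas at different noise levels can recall the same pattern.

\end{document}
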